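\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{fmt}[lemma]{First Main Theorem}
\newtheorem{smt}[lemma]{Second Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cL{\mathcal{L}}
\def\lk{\operatorname{lk}}
\def\st{\operatorname{st}}
\def\supp{\operatorname{supp}}

\title{Collapses, Oliver Groups and the Range of the Evasiveness Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The evasiveness conjecture asserts that a non-evasive simplicial complex with a vertex-transitive group of automorphisms is a simplex. We prove that it holds for all direct powers of a finite group $G$ if and only if $G$ is an extension of a group of prime power order by a group of prime power order. For every other $G$, large powers of $G$ act regularly on counterexamples whose decision trees are shorter by a power of the number of vertices. In particular, the conjecture fails for some abelian groups, and for all large powers of every integer which is not a prime power.

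\noindent We also prove that counterexamples with $n$ vertices exist for a set of integers $n$ of density one.

\noindent Both proofs encode an acyclic complex with many orbits of vertices in a complex with a single orbit, and then turn a simple homotopy to a point into a decision tree.
\end{abstract}

\section{Introduction}

Whitehead's theory of simple homotopy types replaces continuous deformations by elementary collapses and expansions. Barmak and Minian \cite{BM1} showed that the theory can be carried out in finite topological spaces, where the elementary move deletes a single point. In a simplicial complex, deleting vertices one at a time leads to more restrictive notions. A complex is \textit{non-evasive} if it is a point or has a vertex whose link and deletion are non-evasive. It is \textit{strong collapsible} \cite{BM2} if it can be reduced to a point by deleting vertices whose links are cones. One has
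$$\text{strong collapsible}\Rightarrow\text{non-evasive}\Rightarrow\text{collapsible}\Rightarrow\text{contractible}\Rightarrow\text{acyclic}.$$

Non-evasiveness comes from complexity theory. Let $K$ be a complex on a set $V$. Denote by $D(K)$ the number of questions ``is $v\in S$?'' that are needed, in the worst case, to decide whether an unknown set $S\subseteq V$ is a face of $K$. Then $K$ is non-evasive exactly when $D(K)<|V|$ \cite{KSS}. The \textit{evasiveness conjecture}, which goes back to Rivest and Vuillemin \cite{RV} and to Kahn, Saks and Sturtevant \cite{KSS}, says that a non-evasive complex with a vertex-transitive group of automorphisms is a simplex. Equivalently, every non-constant monotone transitive Boolean function of $n$ variables requires $n$ queries. The \textit{weak evasiveness conjecture} asks only for $n^{1-o(1)}$ queries \cite{Kul,BDKP}.

\medskip

The conjecture is true when $n$ is a prime power \cite{RV}, and for some small values such as $n=14$ \cite{TWD}. Kahn, Saks and Sturtevant proved it for the groups covered by Oliver's fixed point theorem \cite{Oli}, and Barmak and Minian proved it for strong collapsible complexes \cite{BM2}. On the other side, Illies disproved a non-monotone version \cite{Ill}, and Oliver (see \cite{KSS}) and Lutz \cite{Lut} used the group $A_5$ to construct acyclic and contractible vertex-transitive complexes which are not simplices. We know of no counterexample to the conjecture itself in the literature; see \cite{BMZ} for a survey.

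\medskip

In this paper we ask for which groups, and for which numbers of vertices, the conjecture is true. A \textit{Cayley complex} over a finite group $G$ is a complex on the set $G$ which is invariant under left multiplication and is not the full simplex. A non-evasive Cayley complex is thus a counterexample with a regular group of automorphisms. Our first result says that, up to taking powers, the fixed point theorem is the only obstruction.

\begin{fmt}\label{first}
Let $G$ be a finite group.
\begin{enumerate}
\item[(a)] Suppose that $G$ has a normal subgroup whose order and index are prime powers (possibly $1$). Then every non-evasive complex on which some $G^k$ acts vertex-transitively is a simplex.
\item[(b)] Otherwise there is $\delta>0$ such that, for all large $k$, there is a Cayley complex $K$ over $G^k$ with $D(K)\le |G^k|^{1-\delta}$.
\end{enumerate}
\end{fmt}

Part (a) is due to Kahn, Saks and Sturtevant. Part (b) disproves both conjectures, and gives a converse to the theorem of Rivest and Vuillemin.

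\begin{coro}\label{numbers}
Let $m\ge 2$ be an integer.
\begin{enumerate}
\item[(a)] The evasiveness conjecture holds for $m^k$ vertices for every $k$ if and only if $m$ is a prime power. If it is not, there is $\delta>0$ such that for all large $k$ there is a counterexample with $n=m^k$ vertices and $D\le n^{1-\delta}$.
\item[(b)] The conjecture holds for all the groups $\Z_m^k$ if and only if $m$ has at most two prime divisors.
\end{enumerate}
\end{coro}

A typical integer is not divisible by any high power, so this says little about most $n$. Our second result covers them.

\begin{smt}\label{second}
The set of integers $n$ for which some metabelian group of order $n$ has a non-evasive Cayley complex has natural density one.
\end{smt}

In Section 3 we show that an acyclic Cayley complex yields a non-evasive one over a larger group. The real problem is then to construct acyclic Cayley complexes over prescribed groups. In Section 4 we obtain them from arbitrary fixed point free actions, by representing each vertex as a way of killing the homology of a fixed complex. In Section 5 we obtain them from a congruence for the Euler characteristic. Attaching free orbits of cells, and taking joins to remove torsion, are techniques from the theory of actions on acyclic complexes \cite{Oli}.

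Our results do not settle Karp's conjecture, which is the special case of properties of graphs. The complexes that we construct are very large and the constants $\delta$ are very small. In any case $\delta\le 1/3$, by the lower bound of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}.

\section{Preliminaries}

A \textit{complex} on a finite set $V$ is a family of subsets of $V$, called faces, which contains $\emptyset$ and is closed under taking subsets. The full simplex is denoted by $2^V$ and the join by $*$. For $v\in V$ we write $K\smallsetminus v$ and $\lk(v)$ for the deletion and the link, and $\st(v)=\{\sigma \mid \sigma\cup\{v\}\in K\}$. \textit{Acyclic} refers to reduced integral homology, unless other coefficients are named. We use the nerve theorem \cite{Bjo} and combinatorial Alexander duality \cite{BT}.

We write $K\searrow L$ if $L$ is obtained from $K$ by successively removing pairs $\{\sigma,\sigma\cup\{a\}\}$, in such a way that every intermediate family is closed under subsets. A complex is \textit{collapsible} if all its faces can be removed in this way, the last pair being $\{\emptyset,\{a\}\}$. Cones are collapsible, and so are non-evasive complexes \cite{KSS}. If $K\searrow L$ and $N\cap K\subseteq L$, then $N\cup K\searrow N\cup L$.

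\begin{lemma}\label{join}
Let $L\subseteq K$ and $C'\subseteq C$ be complexes.
\begin{enumerate}
\item[(a)] If $K\searrow L$, then $K*C\searrow (L*C)\cup(K*C')$.
\item[(b)] If $C$ is collapsible, then $K*C\searrow L*C$ and $K*C$ is collapsible.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take the pairs $\{\sigma,\sigma\cup\{a\}\}$ in their order, and remove $\{\sigma\cup\gamma,\sigma\cup\{a\}\cup\gamma\}$ for $\gamma\in C\smallsetminus C'$ by decreasing size. For (b), take the faces $\sigma$ of $K\smallsetminus L$, or of $K$, by decreasing size, and remove the faces $\sigma\cup\gamma$ following a collapse of $C$.
\end{proof}

If $\pi:W\to V$ is onto, the \textit{blow-up} of a complex $K$ on $V$ is $\pi^*K=\{S\subseteq W\mid \pi(S)\in K\}$. It collapses to its induced subcomplex on any subset that maps onto $V$. Indeed, as long as two elements of a fiber remain, the link of one is a cone with apex the other.

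The next lemma is a form of Whitehead's observation that expansions can be performed before collapses \cite{Wh1}.

\begin{lemma}\label{white}
Every contractible complex $A$ is a full subcomplex of a collapsible complex $M$ such that $M\searrow A$.
\end{lemma}
\begin{proof}
Write $K\sim L$ if some complex collapses both to a copy of $K$ and to a copy of $L$. Let $L[2]$ be the blow-up with two copies of each vertex. It collapses to each of its two ends, which are full subcomplexes isomorphic to $L$. If $M_1$ shows that $K\sim L$ and $M_2$ shows that $L\sim N$, then gluing them to the two ends of $L[2]$ shows that $K\sim N$.

Since the Whitehead group of the trivial group vanishes, $A$ is related to a point by simplicial collapses and expansions \cite{Wh2}. Hence some collapsible complex collapses to a copy of $A$. Glue it to one end of $A[2]$ and identify $A$ with the other end.
\end{proof}

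We need three operations on Cayley complexes.

\smallskip

\noindent\textit{Induction.} Let $K$ be a Cayley complex over a subgroup $H\le G$. The sets $S\subseteq G$ with $g^{-1}S\cap H\in K$ for all $g$ form a Cayley complex $K'$ over $G$. It is the join of $[G:H]$ copies of $K$, and $D(K')\le[G:H]D(K)$.

\smallskip

\noindent\textit{Composition.} For $S\subseteq G\times H$ and $g\in G$, let $S_g=\{h\mid (g,h)\in S\}$ be the \textit{slice} over $g$. If $K$ and $L$ are Cayley complexes over $G$ and $H$, the sets $S$ with $\{g\mid S_g\notin L\}\in K$ form a Cayley complex over $G\times H$ with $D\le D(K)D(L)$.

\smallskip

\noindent\textit{Product join.} For complexes $K$ on $V$ and $L$ on $W$, each with at least one vertex, put
$$K\circledast L=\{S\subseteq V\times W\mid \mathrm{pr}_1(S)\in K \text{ or } \mathrm{pr}_2(S)\in L\}.$$
This operation takes Cayley complexes to a Cayley complex over the product.

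\begin{lemma}\label{ast}
With any coefficients, $K\circledast L$ has the homology of $K*L$, compatibly with automorphisms of $K$ and $L$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the subcomplex $(K\times 2^W)\cup(2^V\times L)$ of the product of two simplices. The maps $S\mapsto(\mathrm{pr}_1S,\mathrm{pr}_2S)$ and $(\alpha,\beta)\mapsto\alpha\times\beta$ are inverse homotopy equivalences between the face posets of $K\circledast L$ and $\Omega$. Indeed, one composite is the identity and the other is greater than or equal to it. The chain complex of $(2^V\times 2^W,\Omega)$ is the tensor product of those of $(2^V,K)$ and $(2^W,L)$, and the result follows.
\end{proof}

Our constructions will be shown to be acyclic by means of two lemmas. The first is a homological relative of McCord's theorem \cite{Mcc}.

\begin{lemma}\label{carrier}
Let $M$ be a complex. Suppose that to each $\mu\in M$ is assigned a complex $P(\mu)$, such that $P(\mu)\cap P(\mu')=P(\mu\cap\mu')$ and $P(\mu)$ is acyclic for $\mu\neq\emptyset$. Then $\bigcup_\mu P(\mu)$ has the homology of $M*P(\emptyset)$, with any coefficients. In particular it is acyclic, or $\F_\ell$-acyclic, whenever $M$ is.
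\end{lemma}
\begin{proof}
Put $Q=P(\emptyset)$, and $P(N)=\bigcup_{\mu\in N}P(\mu)$ for a subcomplex $N\subseteq M$. Then $P$ preserves unions and intersections. By acyclic carriers there is an augmented chain map from $M*Q$ to $P(M)$ which is the identity on $Q$ and carries $2^\mu*Q$ into $P(\mu)$. It restricts to a homology isomorphism from $N*Q$ to $P(N)$ when $N=\{\emptyset\}$, and also when $N$ is a non-empty simplex, since then both sides are acyclic. Any other $N$ is a union of two smaller subcomplexes, so the general case follows by induction and Mayer--Vietoris.
\end{proof}

Let $Z=V_1\times\dots\times V_d\times W$ and $T$ be non-empty finite sets, with $|V_i|\ge2$. A \textit{hyperplane of direction $i$} is a subset of $Z$ defined by fixing the $i$-th coordinate, where $1\le i\le d$. We say that $S\subseteq Z\times T$ \textit{fills} $L\subseteq Z$ if its projection to $Z$ contains $L$.

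\begin{lemma}\label{grid}
Let $\cL$ be a set of hyperplanes which contains some, but not all, of the hyperplanes of some direction. Let $\cL'\subseteq\cL$, and let $A\subseteq Z\times T$ fill $Z$. Let $P$ be the complex of those $S\subseteq Z\times T$ such that every hyperplane $L$ filled by $S$ lies in $\cL$, and satisfies $S\cap(L\times T)\subseteq A$ if $L\in\cL'$. Then $P$ is acyclic.
\end{lemma}
\begin{proof}
Let $K$ be the complex of subsets of $Z$ that contain no hyperplane outside $\cL$. Let $p$ be the projection and let $s:Z\to A$ be a section. These are simplicial maps between $P$ and $K$, and $S\cup sp(S)\in P$ for all $S\in P$. Hence $P\simeq K$.

The Alexander dual of $K$ is the union of the simplices $2^{Z\smallsetminus L}$ with $L\notin\cL$. A family of hyperplanes covers $Z$ only if it contains all those of some direction. So the nerve of this union is a cone, whose apex is any $L\notin\cL$ of the direction given in the hypothesis. Thus the dual is contractible and $K$ is acyclic.
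\end{proof}

Finally, $G$ is an \textit{Oliver group} if there is no series $P\trianglelefteq H\trianglelefteq G$ with $H/P$ cyclic and with $P$ and $G/H$ of prime power order.

\begin{theorem}[Oliver \cite{Oli}]\label{oliver}
An Oliver group acts simplicially on some finite contractible complex without a fixed point in its realization. Any other finite group has a fixed point whenever it acts on a finite acyclic complex.
\end{theorem}

\section{From Acyclic to Non-evasive Complexes}

\begin{defi}
A finite group is \textit{admissible} if it has a non-trivial element of odd order, and a cyclic or dihedral subgroup of order at least $10$.
\end{defi}

\begin{theorem}\label{transfer}
Suppose that $G$ has an acyclic Cayley complex, and let $H_1,H_2,\dots$ be admissible groups. Then $G\times H_1\times\dots\times H_j$ has a non-evasive Cayley complex for some $j$.
\end{theorem}

We first obtain a collapsible complex. The idea is that a second join factor provides the new vertices required by Lemma \ref{white}.

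\begin{prop}\label{collapsible}
Under the same hypotheses, $G\times H_1\times\dots\times H_j$ has a collapsible Cayley complex for some $j$.
\end{prop}
\begin{proof}
Induce the given complex to $G_1=G\times H_1$. The result is a join $J=A*C$, where $A$ is the join of two copies and $C$ is the join of the others. The complex $A$ is acyclic and simply connected, hence contractible. Take $M\supseteq A$ as in Lemma \ref{white}, and let $U$ be the set of its vertices outside $A$.

Fix a vertex $z$ of $C$ and let $\st(z)$ be its star in $C$. Put $P=G_1\sqcup U$, and let $\pi:P\to G_1$ be the identity on $G_1$ and send $U$ to $z$. Then
$$\pi^*J=(A*C)\cup(A*2^U*\st(z)).$$
Define $E=\pi^*J\cup(M*C)$. Since $A$ is full in $M$, we have $M\subseteq A*2^U$. Therefore $\pi^*J\cap(M*C)=(A*C)\cup(M*\st(z))$, and $E\searrow\pi^*J$ by Lemma \ref{join}(a). On the other hand, $A*2^U*\st(z)$ meets $M*C$ in $M*\st(z)$, and collapses to it by Lemma \ref{join}(b). So $E\searrow M*C$, and $E$ is collapsible because $M$ is.

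Let $T$ be the product of the next $|P|$ groups $H_i$, one for each $x\in P$. Let $s(x)$ be a non-trivial element of odd order in the factor corresponding to $x$. The elements $s(y)s(x)^{-1}$ with $x\ne y$ are non-trivial and pairwise distinct. Identify $x\in P$ with $(\pi(x),s(x))\in\Gamma=G_1\times T$. It follows that
\begin{equation}\label{sidon}
|P\cap\gamma P|\le1\quad\text{for all }\gamma\in\Gamma\smallsetminus\{1\}.
\end{equation}
Let $B$ be the blow-up of $J$ along $\Gamma\to G_1$. Its induced subcomplex on $P$ is $\pi^*J$. The complex $\Delta=B\cup\bigcup_{\gamma}\gamma E$ is a Cayley complex over $\Gamma$.

Every face outside $B$ has at least two elements, so by (\ref{sidon}) it lies in only one $\gamma E$. We can therefore collapse each $\gamma E$ with $\gamma\ne1$ to $\gamma(\pi^*J)\subseteq B$, and we obtain $\Delta\searrow B\cup E$. Since $B\searrow\pi^*J$, we have $B\cup E\searrow E$. Hence $\Delta$ is collapsible.
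\end{proof}

A collapse removes one pair at a time, whereas a decision tree must choose its next question without knowing which pair is relevant. We shall replace each vertex by a block which can behave in two ways, at the choice of the questioner: as an ordinary vertex, or as a counter which points at one step of the collapse.

\begin{defi}
A \textit{ladder of length $L$} on a group $N$ is a monotone, left invariant map $\psi:2^N\to\{0,\dots,L\}$ with $\psi(\emptyset)=0$ and $\psi(N)=L$, which admits the following two strategies. Each of them asks adaptively about all the elements of $N$ but one, and so leaves two candidates $S\subset S'$ for the unknown set.
\begin{itemize}
\item After the \textit{short strategy}, $\psi(S')-\psi(S)\le1$.
\item After the \textit{long strategy}, either $\psi(S)=\psi(S')$ or $(\psi(S),\psi(S'))=(0,L)$.
\end{itemize}
An outcome with $\psi(S)=\psi(S')$ is called \textit{neutral}.
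\end{defi}

The level sets of the next ladder are the complexes of circular arcs studied in \cite{AAF}.

\begin{lemma}\label{two}
Every admissible group has a ladder of length $2$.
\end{lemma}
\begin{proof}
Suppose first that $N$ is cyclic or dihedral of order $n\ge10$. It acts regularly on the vertices of an $n$-gon, which we identify with $N$ and number cyclically $1,\dots,n$. Let $\lambda(S)$ be the least number of edges in an arc containing $S$, with $\lambda(\emptyset)=0$. Put $\rho=\lceil n/4\rceil$, so that $\rho+2\le\lfloor n/2\rfloor$. Let $\psi(S)$ be $0$, $1$ or $2$ according as $\lambda(S)\le\rho$, $\lambda(S)=\rho+1$ or $\lambda(S)\ge\rho+2$.

For the short strategy, ask about $1,2,\dots,n-1$ until an element $u$ of the set is found. Then ask about everything else except $u+1$. Adding $u+1$ increases $\lambda$ by at most one. If no element is found, the candidates are $\emptyset$ and $\{n\}$, and the outcome is neutral.

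For the long strategy, mark the four points $\lfloor in/4\rfloor$, $1\le i\le4$. Consecutive marks bound arcs of length at most $\rho$, and opposite marks are at distance at least $\rho+2$. Ask about unmarked points until an element $u$ is found. If there is none, the unknown set consists of marks. On such sets $\psi$ takes only the values $0$ and $2$, and we ask about any three marks.

Otherwise $u$ lies between consecutive marks $a$ and $b$. Ask about everything except $a$ and $b$, and let $S_0$ be the set of elements found. If $S_0$ lies between $a$ and $b$, or if $\psi(S_0)=2$, then $\psi$ is constant on the four remaining candidates, and we ask about $b$. In the remaining case, the shortest arc $I$ containing $S_0$ has length at most $\rho+1<n/2$ and contains one of the two marks, say $a$. Every arc of length less than $n/2$ which contains $S_0$ contains $I$. So adding $a$ changes neither $\psi(S_0)$ nor $\psi(S_0\cup\{b\})$. We ask about $b$, and the outcome is neutral.

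For a general admissible group, choose a subgroup $N$ as above and use the maximum of $\psi(h^{-1}S\cap N)$ over the cosets $hN$. The short strategy reads all the cosets but one, and plays short in the last. The long strategy plays long in every coset. If some outcome is neutral, it asks everything except the last element of that coset. Otherwise all the values are $0$ or $2$, and it leaves any one element unasked.
\end{proof}

\begin{lemma}\label{ladder}
A product of $j\ge 1$ admissible groups has a ladder of length $2^j$.
\end{lemma}
\begin{proof}
Let $\psi$ be a ladder of length $L$ on $N$, and $\psi'$ a ladder of length $2$ on $N'$. For $S\subseteq N'\times N$ define
$$\Psi(S)=\sum_{i=1}^L\psi'\big(\{y\in N'\mid\psi(S_y)\ge i\}\big).$$
We show that $\Psi$ is a ladder of length $2L$. In both strategies, if the play in some slice has a neutral outcome, we keep the last element of that slice and ask everything else. So we may assume that this does not happen.

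Follow the long or the short strategy of $\psi'$. Whenever it asks about $y$, play long in the slice over $y$ and then ask about the last element. The value of the slice is $0$ or $L$, and we interpret it as the answer $y\notin Y$ or $y\in Y$. We arrive at two candidates $Y$ and $Y\cup\{y_0\}$.

For the long strategy, play long in the slice over $y_0$. The two possible values of $\Psi$ are $L\psi'(Y)$ and $L\psi'(Y\cup\{y_0\})$, as required. For the short strategy, play short in that slice. Then only one summand of $\Psi$ can change, from $\psi'(Y)$ to $\psi'(Y\cup\{y_0\})$, and it changes by at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Take the collapsible complex $K$ of Proposition \ref{collapsible}, and induce it to the product $\Gamma$ of its group with the next $H_i$. We obtain a Cayley complex $\Delta=K*C$ with $C$ collapsible. Let $v$ be a vertex of $K$. By Lemma \ref{join}(b), $\Delta\smallsetminus v\searrow\lk_\Delta(v)$. So there is a chain
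$$\Delta\smallsetminus v=\Lambda_0\supseteq\Lambda_1\supseteq\dots\supseteq\Lambda_L=\lk_\Delta(v)$$
of complexes in which each step removes one pair or nothing, and we may take $L$ to be a positive power of $2$. By Lemma \ref{ladder}, a product $N$ of further groups $H_i$ has a ladder $\psi$ of length $L$.

Let $\Omega$ be the set of functions $x:\Gamma\to\{0,\dots,L\}$ such that
$$\supp(x)\smallsetminus\{gv\}\in g\Lambda_{x(gv)}\quad\text{for some }g\in\Gamma.$$
It is invariant under $\Gamma$ and closed under decreasing $x$. We claim that if $x(w)\in\{0,L\}$ for all $w\ne v$, then
\begin{equation}\label{corner}
x\in\Omega\iff\supp(x)\smallsetminus\{v\}\in\Lambda_{x(v)}.
\end{equation}
Only the case of a witness $g\ne1$ needs an argument. Then $gv\ne v$, so $x(gv)$ is $0$ or $L$, and in both cases $\supp(x)\in\Delta$. Hence $\supp(x)\smallsetminus\{v\}$ belongs to $\Lambda_0$ if $x(v)=0$, and to $\Lambda_L\subseteq\Lambda_{x(v)}$ if $x(v)>0$.

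Declare $S\subseteq\Gamma\times N$ to be a face if the function $w\mapsto\psi(S_w)$ lies in $\Omega$. This defines an invariant complex. By (\ref{corner}) it is not the full simplex, since $\Delta$ is not.

To decide whether $S$ is a face, play short in the slice over $v$ and long in all the other slices. If some outcome is neutral, the last element of that slice need never be asked about. Otherwise one question remains in each slice. For $w\ne v$ it decides whether the value is $0$ or $L$. For $v$ it decides whether the value is $i$ or $i+1$, for some known $i$. Let $Y$ be the set of $w\ne v$ with value $L$. By (\ref{corner}), we must decide whether $Y\in\Lambda_i$ or whether $Y\in\Lambda_{i+1}$, according to the value at $v$.

If $\Lambda_i=\Lambda_{i+1}$, the question at $v$ is unnecessary. Otherwise the two complexes differ by a pair $\{\sigma,\sigma\cup\{a\}\}$, and we ask all the questions except those at $v$ and $a$. If $Y\smallsetminus\{a\}\ne\sigma$, the question at $v$ is unnecessary. If $Y\smallsetminus\{a\}=\sigma$, then $S$ is a face exactly when the value at $v$ is $i$, and the question at $a$ is unnecessary. So the complex is non-evasive.
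\end{proof}

\section{Powers of a Group: The First Main Theorem}

The complexes given by Oliver's theorem have many orbits of vertices. We now encode them in complexes with a single orbit.

\begin{theorem}\label{realize}
If $G$ is an Oliver group, then some power of $G$ has an acyclic Cayley complex.
\end{theorem}

We fix some notation for the proof. Take a contractible complex as in Theorem \ref{oliver}, subdivide it barycentrically, and let $Y$ be its finite space, that is, the poset of its non-empty faces. Every stabilizer $G_y$ is a proper subgroup, and $y\le y'$ implies $G_{y'}\le G_y$. Let $d$ be the number of orbits of $G$ in $Y$, and number them $1,\dots,d$. For a large integer $k$ put $s=2k+d+1$, and write
$$\Gamma=G^s=X\times\Gamma',\qquad \Gamma'=V_1\times\dots\times V_d\times W\times T,$$
where $X=W=G^k$ and $V_i=T=G$.

Let $M$ be the order complex of $Y^s$. It is a contractible $\Gamma$-complex with $|Y|^s$ vertices, and its faces have at most $m=s|Y|$ vertices. The stabilizer of a vertex $u$ is a product of proper subgroups, one in each factor $G$. We write $W_u$ and $T_u$ for its parts in $W$ and $T$. Its parts in $X$ and in $W$ have index at least $2^k$. The \textit{type} of $u$ is the number of the orbit of its $T$-coordinate.

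We regard $\Gamma'$ as $Z\times T$, where $Z=V_1\times\dots\times V_d\times W$, and use the terminology of Lemma \ref{grid}. First we give each vertex a code.

\begin{lemma}\label{codes}
For large $k$ there are sets $A_u\subseteq\Gamma'$, one for each vertex $u$ of $M$, such that $A_{\gamma u}=\gamma A_u$ for $\gamma\in\Gamma'$, each $A_u$ fills $Z$, and $A_u\cap A_{u'}$ fills no hyperplane when $u\ne u'$ have the same type.
\end{lemma}
\begin{proof}
The stabilizer in $\Gamma'$ of a pair $(u,z)$ with $z\in Z$ is $T_u$. For one pair $(u,z)$ in each orbit, choose a right coset of $T_u$ in the fiber $\{z\}\times T$, uniformly and independently. Translating these choices defines an equivariant family of sets $A_u$ which fill $Z$.

Let $u\ne u'$ have the same type. If $u'=tu$ with $t\in T$, then $A_u$ and $A_{u'}$ are disjoint, since $t\notin T_u$. Otherwise $(u,z)$ and $(u',z)$ lie in different orbits for every $z$, so the two cosets over $z$ are independent. A group is never the product of two conjugate proper subgroups, so $T_{u'}T_u\ne T$. Hence the two cosets are disjoint with probability at least $1/|G|$.

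Given a hyperplane, consider $|W|$ of its points which differ only in the $W$-coordinate. Each random choice affects $A_u$ or $A_{u'}$ over at most $|W_u|+|W_{u'}|\le2^{1-k}|W|$ of these points, and each point involves two choices. So we can select at least $2^{k-2}$ points which involve pairwise distinct choices. The probability that $A_u\cap A_{u'}$ fills the hyperplane is therefore at most $(1-1/|G|)^{2^{k-2}}$. There are only $2^{O(k)}$ pairs of vertices and hyperplanes, and the result follows.
\end{proof}

Let $Q$ be the complex of subsets of $\Gamma'$ which fill no hyperplane.

\begin{lemma}\label{fillings}
For large $k$ there are pairwise disjoint families $F_u$ of subsets of $\Gamma'$, disjoint from $Q$ and not containing $\Gamma'$, such that $F_{\gamma u}=\gamma F_u$ for $\gamma\in\Gamma'$ and each $Q\cup F_u$ is an acyclic complex.
\end{lemma}
\begin{proof}
For one vertex $u$ in each $\Gamma'$-orbit, say of type $i$, let $\cL_u$ be an orbit of its stabilizer on the hyperplanes of direction $i$. Extend this choice equivariantly. The stabilizer of $u$ in $V_i$ is proper, so $\cL_u$ contains some but not all of the hyperplanes of direction $i$.

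Let $F_u$ consist of the sets $S\notin Q$ such that every hyperplane $L$ filled by $S$ lies in $\cL_u$ and satisfies $S\cap(L\times T)\subseteq A_u$. Then $\Gamma'\notin F_u$, and $Q\cup F_u$ is acyclic by Lemma \ref{grid}. Suppose that $S\in F_u\cap F_{u'}$, and let $L$ be a hyperplane filled by $S$. Both vertices have the direction of $L$ as their type, and $A_u\cap A_{u'}$ fills $L$. So $u=u'$ by Lemma \ref{codes}.
\end{proof}

Next we assign to each vertex the slices in which it may appear.

\begin{lemma}\label{private}
For large $k$ there are sets $C_u\subseteq X$, with $C_{(x,\gamma)u}=xC_u$ for all $(x,\gamma)\in\Gamma$, such that for every non-empty face $\mu$ of $M$ some $c\in X$ belongs to $C_u$ for exactly one $u\in\mu$.
\end{lemma}
\begin{proof}
Select each $\Gamma$-orbit of pairs $(u,c)$, $c\in X$, independently with probability $1/m$, and put $c\in C_u$ if the orbit of $(u,c)$ is selected.

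Let $\mu$ be a non-empty chain, with minimum $u_0$. Its elements lie in different orbits, and their stabilizers are contained in that of $u_0$. Choose $2^k$ elements $c\in X$ in different orbits of the stabilizer of $u_0$. The pairs $(u,c)$ with $u\in\mu$ then lie in pairwise different orbits. So, independently for these $c$, the probability that $c\in C_u$ for $u=u_0$ and no other $u\in\mu$ is at least $\frac1m(1-\frac1m)^{m-1}\ge\frac1{3m}$. The condition therefore fails for $\mu$ with probability at most $\exp(-2^k/3m)$. Since $m=O(k)$ and $M$ has $2^{O(k^2)}$ faces, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
For $\mu\in M$, let $P(\mu)$ be the complex of those $S\subseteq X\times\Gamma'$ such that
$$S_c\in Q\cup\bigcup_{u\in\mu,\ c\in C_u}F_{c^{-1}u}\qquad\text{for all }c\in X.$$
Here $c^{-1}u$ refers to the action of the factor $X$ on $M$. Since $X$ commutes with $\Gamma'$, we have $P(\gamma\mu)=\gamma P(\mu)$ for all $\gamma\in\Gamma$. No $P(\mu)$ contains $\Gamma$ as a face. So $\Delta=\bigcup_\mu P(\mu)$ is a Cayley complex over $\Gamma$.

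The families $F_u$ are disjoint, and thus $P(\mu)\cap P(\mu')=P(\mu\cap\mu')$. Each $P(\mu)$ is a join of complexes indexed by $c\in X$. If $\mu\ne\emptyset$, then by Lemma \ref{private} one of these factors has the form $Q\cup F_{c^{-1}u}$. This factor is acyclic, and so is $P(\mu)$. By Lemma \ref{carrier}, $\Delta$ is acyclic.
\end{proof}

\begin{lemma}\label{square}
Suppose that $G$ has no normal subgroup whose order and index are prime powers. Then $G^2$ is an admissible Oliver group.
\end{lemma}
\begin{proof}
Suppose that $P\trianglelefteq H\trianglelefteq G^2$, where $P$ is a $p$-group, $H/P$ is cyclic and $G^2/H$ is a $q$-group. Let $N$ be the smallest normal subgroup of $G$ whose index is a power of $q$, and let $O$ be the largest normal $p$-subgroup of $N$. Then $N^2\le H$, so $(N/O)^2$ is cyclic. This forces $N=O$, contrary to the hypothesis. Hence $G^2$ is an Oliver group.

The order of $G$ has at least two prime divisors, so $G$ has a non-trivial element of odd order. If one of these primes is at least $5$, or if $G$ has an element of order $4$, then $G^2$ has an element of order at least $10$. Otherwise the primes are $2$ and $3$, and all non-trivial $2$-elements are involutions. They do not all commute, since $G$ has no normal Sylow $2$-subgroup. The product of two non-commuting involutions has order divisible by $3$, so $G$ contains $S_3$. Then $G^2$ contains $S_3\times\Z_2$, which is dihedral of order $12$.
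\end{proof}

\begin{proof}[Proof of the First Main Theorem]
In case (a), no $G^k$ is an Oliver group. A non-evasive complex is acyclic, so $G^k$ has a fixed point by Theorem \ref{oliver}, and hence an invariant non-empty face. By transitivity this face contains all the vertices.

In case (b), apply Theorem \ref{realize} to $G^2$, and then Theorem \ref{transfer} with $H_i=G^2$ for all $i$. We obtain a Cayley complex over some $G^{k_0}$ with $D\le|G|^{k_0}-1$. Write $k=jk_0+r$ with $0\le r<k_0$. Composing $j$ copies and inducing to $G^k$ gives a Cayley complex with $D\le|G|^r(|G|^{k_0}-1)^j$. This is at most $|G|^{(1-\delta)k}$ for a suitable $\delta>0$ and all large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{numbers}]
Part (b) is the case $G=\Z_m$. In part (a), prime powers are covered by \cite{RV}. If $m$ is divisible by distinct primes $p$ and $q$, choose $a,b\ge1$ with $p\mid q^a-1$ and $q\mid p^b-1$. Let
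$$G=(\F_{q^a}\rtimes\Z_p)\times(\F_{p^b}\rtimes\Z_q),$$
where the cyclic groups act by multiplication by roots of unity. Neither Sylow subgroup is normal, so some $G^{k_0}$ has a non-evasive Cayley complex. Its order divides some $m^{k_1}$. Inducing to a product with a cyclic group gives a non-evasive Cayley complex with $m^{k_1}$ vertices. We conclude by composition and induction, as above.
\end{proof}

\section{Almost All Orders: The Second Main Theorem}

To treat a typical integer we need acyclic Cayley complexes over groups of squarefree order, with much freedom in the choice of the primes. We begin with the weakest trace of acyclicity, the vanishing of the reduced Euler characteristic $\tilde\chi$.

\begin{lemma}\label{euler}
Let $q<q'\le q^2$ be primes, with $q$ sufficiently large. Then $\Z_{qq'}$ has a Cayley complex $\Sigma$ with $\tilde\chi(\Sigma)=0$ which contains all the sets of at most $10$ elements, and whose reduced homology, with any coefficients, vanishes outside degrees $9$ and $10$.
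\end{lemma}
\begin{proof}
Start from all the subsets of $\Z_q$ with at most $4$ elements, and add orbits of $5$-element sets one at a time. Each orbit adds $q$ to $\tilde\chi$, and there are $\binom q5/q\ge q'$ orbits. So we obtain a Cayley complex $A$ of dimension at most $4$ with $q'\mid\tilde\chi(A)$. In the same way we find $B$ over $\Z_{q'}$ with $q\mid\tilde\chi(B)$. By Lemma \ref{ast}, $\Sigma_0=A\circledast B$ has no homology above degree $9$, and $qq'\mid\tilde\chi(\Sigma_0)$.

Let $\Sigma_1$ and $\Sigma_2$ be obtained from $\Sigma_0$ by adding all the sets of at most $10$ and at most $11$ elements, respectively. Their reduced homology is concentrated in degrees $9$ and $10$, respectively. Thus $\tilde\chi(\Sigma_1)\le0\le\tilde\chi(\Sigma_2)$. As $q>11$, all the added orbits are free, and so $qq'\mid\tilde\chi(\Sigma_1)$. Passing from $\Sigma_1$ to $\Sigma_2$ one orbit at a time raises $\tilde\chi$ in steps of $qq'$. Some intermediate complex $\Sigma$ therefore has $\tilde\chi(\Sigma)=0$, and it has the other properties too.
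\end{proof}

The two homology groups of $\Sigma$ over a field have the same dimension, but they need not be isomorphic representations. One more factor makes them so.

\begin{lemma}\label{frob}
Let $q,q'$ be as above, let $p\equiv1\pmod{qq'}$ be a prime, and let $G=\F_p\rtimes\Z_{qq'}$, where $\Z_{qq'}$ acts faithfully. Then $G$ has a $9$-connected Cayley complex $\Delta$ with the following property. For every prime $\ell\nmid|G|$, its reduced homology over $\F_\ell$ vanishes outside degrees $10$ and $11$, and in these two degrees it gives isomorphic $\F_\ell G$-modules.
\end{lemma}
\begin{proof}
The group $G$ acts on $\Z_{qq'}$ through its quotient, and on $\F_p$ by affine maps. The action on the product is regular. Let $\Delta$ be the product join of $\Sigma$ with the discrete complex on $\F_p$. By Lemma \ref{ast}, $\tilde H_i(\Delta)=\tilde H_{i-1}(\Sigma)\otimes I$, where $I$ is the reduced permutation module of $\F_p$. Since $\Delta$ contains all triangles, it is simply connected, and hence $9$-connected.

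An element of $G$ which is not a translation fixes exactly one point of $\F_p$, so the Brauer character of $I$ vanishes on it. Translations act trivially on $\Sigma$. Therefore $\tilde H_{i-1}(\Sigma;\F_\ell)\otimes I$ has the Brauer character of a sum of $\dim\tilde H_{i-1}(\Sigma;\F_\ell)$ copies of $I$. The two relevant dimensions agree, because $\tilde\chi(\Sigma)=0$. As $\ell\nmid|G|$, the two modules are isomorphic.
\end{proof}

We now cancel these modules against each other by attaching cells. The important point is that the number of orbits of new vertices stays bounded while the group grows.

\begin{lemma}\label{cells}
Let $G$, $\Delta$ and $\ell$ be as in Lemma \ref{frob}. There is an integer $h$ with the following property. For all sufficiently large distinct primes $x$ and $r$, the group $\Gamma=G\times\Z_x\times\Z_r$ acts on an $\F_\ell$-acyclic complex $M$ such that:
\begin{enumerate}
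\item[(i)] $\Delta$ is a full subcomplex of $M$, on which $\Gamma$ acts through $G$;
\item[(ii)] the other vertices form free orbits $\Gamma u_1,\dots,\Gamma u_h$;
\item[(iii)] if $\gamma u_a$ and $\gamma'u_b$ are distinct vertices of a face, then $a\ne b$ and the $\Z_x$-components of $\gamma$ and $\gamma'$ differ by $0$ or $\pm1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose maps $f_1,\dots,f_m$ from $S^{10}$ which generate $\pi_{10}(\Delta)$. Let $\Z_n$ be a cyclic group with generator $t$, acting trivially on $\Delta$. Form $W_n$ by attaching to $\Delta$ an $11$-cell $gt^je_i$ along $gf_i$, for all $i$, all $g\in G$ and all $j\in\Z_n$. This is a $10$-connected $(G\times\Z_n)$-complex, with no $\F_\ell$-homology above degree $11$. Put $R=\F_\ell G$. With coefficients in $\F_\ell$ there is an exact sequence
\begin{equation}\label{exact}
0\to H_{11}(\Delta)\to H_{11}(W_n)\to R[\Z_n]^m\to H_{10}(\Delta)\to0 .
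\end{equation}
For $n=1$, Maschke's theorem and Lemma \ref{frob} show that $H_{11}(W_1)\cong R^m$. Choose a basis $z_1,\dots,z_m$. Let $\phi$ be the endomorphism of $R^m$ which sends $e_i$ to the image of $z_i$ under (\ref{exact}).

For $n\ge2$, regard $W_1$ as the part of $W_n$ with $j=0$. The classes
$$y_i=z_i+e_i-te_i$$
lie in the subcomplex $W'$ formed by $\Delta$ and the cells with $j\in\{0,1\}$. This subcomplex is $10$-connected and does not depend on $n$. By the Hurewicz theorem, each $y_i$ is represented by a map $S^{11}\to W'$. Form $M$ by attaching to $W_n$ a free orbit of $12$-cells along each of these maps.

Suppose that $\ell\nmid n$. Then $M$ is $\F_\ell$-acyclic provided that the map $R[\Z_n]^m\to H_{11}(W_n)$ defined by the $y_i$ is bijective. We extend scalars and check this on each eigenspace of $t$. For the eigenvalue $1$, the folding map $W_n\to W_1$ identifies the eigenspace with $H_{11}(W_1)$, by (\ref{exact}). It sends $y_i$ to $z_i$, so our map is bijective there. For an eigenvalue $\zeta\ne1$, the outer terms of (\ref{exact}) disappear and our map becomes $\phi+(1-\zeta)$. This is invertible for all but finitely many $\zeta$. So it suffices to take $n=xr$ with $x$ and $r$ large distinct primes. We identify $\Z_n$ with $\Z_x\times\Z_r$ so that $t=(1,1)$.

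Finally, we perform each attachment simplicially. We use the mapping cylinder of a simplicial map from a triangulated sphere, with a cone on its free end. Fix one such triangulation for each of the $2m$ orbits of cells, independently of $n$, and translate it. Let $u_1,\dots,u_h$ be the new vertices of these $2m$ models. Properties (i) and (ii) are clear. The new vertices of a face come from at most one $12$-cell, say with exponent $j$, and at most one $11$-cell, which then has exponent $j$ or $j+1$. This gives (iii).
\end{proof}

\begin{prop}\label{modl}
Let $G$ and $\ell$ be as in Lemma \ref{frob}. For all sufficiently large distinct primes $x$ and $r$, the group $\Gamma=G\times\Z_x\times\Z_r$ has an $\F_\ell$-acyclic Cayley complex.
\end{prop}
\begin{proof}
Take $M$ from Lemma \ref{cells}, with $x>2h$ and $r>h$. We use Lemma \ref{grid} with $Z=G\times\Z_x$ and $T=\Z_r$. The hyperplanes are the \textit{rows} $\{g\}\times\Z_x$ and the \textit{columns} $G\times\{c\}$. The vertices of $\Delta$ will be represented by rows, and the new vertices by sets lying over columns. Put
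$$A(u_a)=\{(1,2a,a)\}\cup\{(g,2a,0)\mid g\ne1\},\qquad A(\gamma u_a)=\gamma A(u_a).$$
Each $A(u)$ projects bijectively onto a column. The set $\gamma A(u_a)$ determines $\gamma$ and $a$. Indeed, the $\Z_r$-component of $\gamma$ is the third coordinate common to all its elements but one. The exceptional element then gives $a$ and the $G$-component, and the column gives the $\Z_x$-component. By (iii), the new vertices of a face of $M$ lie over distinct columns, and they use at most $h<x$ columns.

Write a face of $M$ as $\mu=\alpha\cup\upsilon$, where $\alpha\in\Delta$ and $\upsilon$ consists of new vertices. Let $P(\mu)$ be the complex of those $S\subseteq\Gamma$ such that:
\begin{itemize}
\item every row filled by $S$ is indexed by an element of $\alpha$;
\item over every column filled by $S$, the set $S$ coincides with $A(u)$ for some $u\in\upsilon$.
\end{itemize}
Then $P(\gamma\mu)=\gamma P(\mu)$ and $P(\mu)\cap P(\mu')=P(\mu\cap\mu')$.

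If $\mu\ne\emptyset$, then $P(\mu)$ is acyclic by Lemma \ref{grid}. Here $\cL'$ consists of the columns of $\upsilon$, and $\cL$ consists of these and the rows of $\alpha$. The set $A$ agrees with $A(u)$ over the column of each $u\in\upsilon$, and is everything over the other columns. The hypothesis on $\cL$ holds because $\alpha\ne G$ and $\upsilon$ does not use all the columns.

Hence $\bigcup_\mu P(\mu)$ is $\F_\ell$-acyclic by Lemma \ref{carrier}. It is invariant, and $\Gamma$ is not a face, because $G\notin\Delta$.
\end{proof}

\begin{proof}[Proof of the Second Main Theorem]
Call a set $\Pi$ of primes \textit{rich} if it contains infinitely many pairs $q<q'\le q^2$ and, for every $m$, infinitely many primes congruent to $1$ modulo $m$. We claim that if $\Pi$ is rich, then there is a non-evasive Cayley complex over a metabelian group whose order is a product of distinct primes of $\Pi$.

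By Proposition \ref{modl}, for each prime $\ell$ there is an $\F_\ell$-acyclic Cayley complex $K_\ell$ over a metabelian group of order $qq'pxr$. The five primes can be taken in $\Pi$, distinct from each other and from any finite set of primes already used. Construct $K_2$ first. Its reduced integral homology is finite, so it is $\F_\ell$-acyclic for all but finitely many $\ell$. Construct $K_\ell$ for each exceptional $\ell$, always with new primes. By Lemma \ref{ast}, the product join of these complexes and $K_2$ is $\F_\ell$-acyclic for every $\ell$, and hence acyclic. The claim now follows from Theorem \ref{transfer}, taking for the $H_i$ the cyclic groups whose orders are the unused primes of $\Pi$ greater than $10$.

Choose $\Pi$ at random, including each prime $p$ independently with probability $1/p$. The reciprocals of the primes congruent to $1$ modulo $m$ have a divergent sum. By Mertens' theorem, the probability that $\Pi$ meets both intervals $(y,y^{\sqrt2}]$ and $(y^{\sqrt2},y^2]$ tends to a positive limit as $y\to\infty$. By the second Borel--Cantelli lemma, $\Pi$ is almost surely rich.

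So, given $\varepsilon>0$, there is $y$ such that, with probability at least $1-\varepsilon$, the claim can be satisfied using only primes of $\Pi$ below $y$. By the Chinese remainder theorem, the set of prime divisors of $n$ below $y$ has the same distribution, in the sense of natural density, as the part of $\Pi$ below $y$. Hence, for a set of integers $n$ of density at least $1-\varepsilon$, there is a metabelian group $G$ with a non-evasive Cayley complex and with order dividing $n$. Inducing this complex to $G\times\Z_{n/|G|}$ gives a non-evasive Cayley complex over a metabelian group of order $n$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAF} M. Adamaszek, H. Adams, F. Frick, C. Peterson and C. Previte-Johnson. \textit{Nerve complexes of circular arcs}. Discrete Comput. Geom. 56 (2016), 251--273.

\bibitem{BDKP} N. Balaji, S. Datta, R. Kulkarni and S. Podder. \textit{Graph properties in node-query setting: effect of breaking symmetry}. arXiv:1510.08267.

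\bibitem{BM1} J.A. Barmak and E.G. Minian. \textit{Simple homotopy types and finite spaces}. Adv. Math. 218 (2008), 87--104.

\bibitem{BM2} J.A. Barmak and E.G. Minian. \textit{Strong homotopy types, nerves and collapses}. Discrete Comput. Geom. 47 (2012), 301--328.

\bibitem{Bjo} A. Bj\"orner. \textit{Topological methods}. Handbook of Combinatorics, Elsevier (1995), 1819--1872.

\bibitem{BMZ} A. Bj\"orner, J. Matou\v sek and G.M. Ziegler. \textit{Using Brouwer's fixed point theorem}. arXiv:1409.7890.

\bibitem{BT} A. Bj\"orner and M. Tancer. \textit{Combinatorial Alexander duality: a short and elementary proof}. Discrete Comput. Geom. 42 (2009), 586--593.

\bibitem{Ill} N. Illies. \textit{A counterexample to the generalized Aanderaa--Rosenberg conjecture}. Inform. Process. Lett. 7 (1978), 154--155.

\bibitem{KSS} J. Kahn, M. Saks and D. Sturtevant. \textit{A topological approach to evasiveness}. Combinatorica 4 (1984), 297--306.

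\bibitem{Kul} R. Kulkarni. \textit{Evasiveness through a circuit lens}. Proc. 4th Innovations in Theoretical Computer Science (2013).

\bibitem{Lut} F.H. Lutz. \textit{Examples of $\Z$-acyclic and contractible vertex-homogeneous simplicial complexes}. Discrete Comput. Geom. 27 (2002), 137--154.

\bibitem{Mcc} M.C. McCord. \textit{Singular homology groups and homotopy groups of finite topological spaces}. Duke Math. J. 33 (1966), 465--474.

\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R.A. Servedio. \textit{Every decision tree has an influential variable}. Proc. 46th FOCS (2005); arXiv:cs/0508071.

\bibitem{Oli} R. Oliver. \textit{Fixed-point sets of group actions on finite acyclic complexes}. Comment. Math. Helv. 50 (1975), 155--177.

\bibitem{RV} R.L. Rivest and J. Vuillemin. \textit{On recognizing graph properties from adjacency matrices}. Theoret. Comput. Sci. 3 (1976), 371--384.

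\bibitem{TWD} G. Tong, W. Wu and D.-Z. Du. \textit{On Rivest--Vuillemin conjecture for fourteen variables}. arXiv:1701.02374.

\bibitem{Wh1} J.H.C. Whitehead. \textit{Simplicial spaces, nuclei and $m$-groups}. Proc. London Math. Soc. 45 (1939), 243--327.

\bibitem{Wh2} J.H.C. Whitehead. \textit{Simple homotopy types}. Amer. J. Math. 72 (1950), 1--57.

\end{thebibliography}
\end{document}
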